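\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\crys}{{\rm crys}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\Ainf}{A_{\rm inf}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\title[$p$-adic K3 surfaces and Salem numbers]{Automorphisms of $p$-adic K3 surfaces and Salem numbers}
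\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a global Torelli theorem and the surjectivity of the period map for rigid analytic K3 surfaces, algebraic or not, with supersingular good reduction in characteristic $p\ge 5$. We deduce that the automorphisms of positive entropy of non-projective complex K3 surfaces have exact $p$-adic counterparts, precisely at the primes which do not split in the Salem field.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A Salem number of degree $22$ is never the spectral radius of an automorphism of an algebraic K3 surface in characteristic $0$. Two ways around this are known. One may give up algebraicity: McMullen \cite{Mc02} and Gross and McMullen \cite{GMc02} found such automorphisms on complex K3 surfaces without curves. One may also give up characteristic $0$: the supersingular K3 surface $X(p)$ of Artin invariant $1$ has such automorphisms, by \cite{BC13}, \cite{EO14}, \cite{EOY14} and later work (see \cite[Thm.~1.1]{Br16}). They lift to no algebraic K3 surface in characteristic $0$.

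\medskip

In \cite{EOY14}, Esnault, Oguiso and Yu ask how the two kinds of examples are related. Brandhorst and Gonz\'alez-Alonso \cite{BG16} carried McMullen's lattice methods over to the supersingular case. We give a geometric link. It consists of non-algebraic K3 surfaces over $p$-adic fields, which have the same classification as the complex examples and which reduce to supersingular K3 surfaces.

\medskip

Throughout, $p\ge5$, $k=\bar\F_p$, $W=W(k)$, $K_0=W[1/p]$, and $\bar K$ is an algebraic closure of $K_0$. A {\it model} is a smooth proper formal scheme $\fX$ over the ring of integers of a finite extension $K\subset\bar K$ of $K_0$, such that the special fiber $X_0$ is a K3 surface. We call its rigid analytic generic fiber $X$ a {\it $p$-adic K3 surface}. Thus good reduction is part of the definition, and algebraicity is not. We enlarge $K$ freely. Isomorphisms are those of rigid spaces, and need not extend to models. Over any field, the {\it determinant} of an automorphism of a K3 surface is its eigenvalue on the $2$-form. A complex K3 surface with an automorphism of positive entropy is non-projective exactly when the determinant is a root of a Salem polynomial.

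\medskip

Our main result is
\begin{theorem}\label{IntroThm1}
Let $S$ be a Salem polynomial of degree at least $4$. Put $F=\Q[t]/(S)=\Q(\alpha)$, where $\alpha$ is the class of $t$, and $F^+=\Q(\alpha+\alpha^{-1})$. Let $\delta\in\C\setminus\R$ and $\delta_p\in\bar K$ be roots of $S$, and let $\fp$ be the prime of $F^+$ induced by the embedding $\alpha\mapsto\delta_p$.
\begin{itemize}
\item[(1)] If $\fp$ splits in $F$, no automorphism of a $p$-adic K3 surface has determinant $\delta_p$.
\item[(2)] If $\fp$ does not split in $F$, the following groupoids are equivalent:
\begin{itemize}
\item[(a)] complex K3 surfaces $Y$ with an automorphism $g$ of determinant $\delta$;
\item[(b)] $p$-adic K3 surfaces $X$ with an automorphism $f$ of determinant $\delta_p$.
\end{itemize}
For corresponding pairs, $g$ and $f$ have the same characteristic polynomial on $H^2_{\dR}$, and one has $\Pic(Y)\simeq\Pic(X)$ and $\Aut(Y)\simeq\Aut(X)$. The surface $X$ is not algebraic, and its reduction is supersingular.
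\end{itemize}
\end{theorem}

The prime $p$ may divide the discriminant of $S$. In the maximal degree one obtains a complete answer.

\begin{corollary}\label{IntroCor}
A Salem polynomial $S$ of degree $22$ is the characteristic polynomial of an automorphism of a $p$-adic K3 surface if and only if $|S(1)|$ and $|S(-1)|$ are squares and some prime of $F^+$ above $p$ does not split in $F$.
\end{corollary}

By Chebotarev's theorem, the last condition holds for a set of primes of positive density and fails for another such set. So the entropies of K3 surfaces with good reduction depend on $p$, although all these surfaces live in characteristic $0$.

\medskip

Theorem~\ref{IntroThm1} comes from a classification of the surfaces themselves. A model with supersingular special fiber has a {\it period datum} $(\Lambda,\ell,T,\sK)$. Here $\Lambda={\rm NS}(X_0)[1/p]$, the line $\ell\subset\Lambda\otimes\bar K$ is spanned by the $2$-form, $T$ is the second \'etale cohomology group of the geometric generic fiber with coefficients in $\Z_p(1)$, and $\sK\subset\Lambda_\R$ is a cone which replaces the K\"ahler cone. Abstract period data are introduced in Definition~\ref{def:period}.

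\begin{theorem}\label{IntroThm2}
The period datum defines an anti-equivalence from the groupoid of $p$-adic K3 surfaces with supersingular reduction to the groupoid of all period data.
\end{theorem}

For polarized K3 surfaces, Kreutz \cite{Kr22} uniformizes the locus of supersingular reduction by means of Shimura varieties. Without a polarization this route is closed, and we combine Ogus' Torelli theorem with two other ingredients. The first one, Theorem~\ref{thm:lifts}, classifies lifts by $(\ell,T)$. It rests on \cite{BMS18}, and its Frobenius argument is of the kind used for displays in \cite{LZ19} and \cite{Lau21}. The second one, Theorem~\ref{thm:flops}, factors isomorphisms into flops. For algebraic K3 surfaces this is due to Liedtke and Matsumoto \cite{LM18}, see also \cite{CLL19}. Having no line bundles at our disposal, we adapt the cycle argument of Burns and Rapoport \cite{BR75}.

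\medskip

As a complement, we note that for some of the automorphisms of $X(p)$ mentioned above, algebraicity is the only obstruction to lifting. (For liftings of tame automorphisms, see \cite{Ja14}.)

\begin{proposition}\label{IntroProp}
The surface $X(p)$ has an automorphism which lifts to a model over $W$, and the characteristic polynomial of which is a Salem polynomial of degree $22$.
\end{proposition}

Several questions remain open. We prove nothing for $p=2,3$, nor for rigid K3 surfaces with bad reduction. The equivalence of Theorem~\ref{IntroThm1} depends on choices and is built from cohomology, so it does not compare orbits. In particular we do not know whether the multipliers of the periodic points of $g$ are algebraic numbers, and whether they agree with those of $f$ for a suitable choice of the equivalence.

\section{Preliminaries on K3 surfaces and Salem numbers}\label{sec:k3}

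This section collects the classical results which we use.

\subsection{Lattices}\label{ss:lattices}
A {\it root} is a vector $r$ with $(r,r)=-2$, and $s_r(x)=x+(x,r)r$ is the associated reflection. In a real quadratic space of signature $(1,n)$, a {\it chamber} for a set of roots is a connected component of the complement of their orthogonal hyperplanes in $\{(x,x)>0\}$. An isometry of such a space has at most one eigenvalue of absolute value $>1$, counted with multiplicity.

A {\it Salem polynomial} is a monic irreducible polynomial in $\Z[t]$ with two real roots $\lambda>1$ and $\lambda^{-1}$, and all other roots on the unit circle. If an isometry as above preserves a lattice and each component of $\{(x,x)>0\}$, its characteristic polynomial has at most one Salem factor, and its other factors are cyclotomic \cite{Mc02}.

The letter $\Lambda$ always denotes a free $\Z[1/p]$-module with an even symmetric form of signature $(1,21)$ and of determinant $-1$ up to an even power of $p$. No even unimodular $\Z$-lattice has this signature. Therefore
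\begin{equation}\label{eq:noselfdual}
\Lambda\otimes\Q_p \text{ contains no self-dual $\Z_p$-lattice.}
\end{equation}

\subsection{Torelli theorems}\label{ss:torelli}
Over $\C$, the functor $Y\mapsto(H^2(Y,\Z),H^{2,0}(Y),\text{K\"ahler cone})$ is an anti-equivalence from K3 surfaces to triples $(L,\C\omega,\sK)$ of the following kind \cite[Ch.~7, 8]{Huy16}. The lattice $L$ is even unimodular of signature $(3,19)$, one has $(\omega,\omega)=0$ and $(\omega,\bar\omega)>0$, and $\sK$ is a chamber in $L_\R\cap\omega^\perp$ for the roots of $L\cap\omega^\perp$.

For a K3 surface $X_0$ over $k$ we write $N(X_0)$ for the N\'eron-Severi lattice and $H(X_0)=H^2_\crys(X_0/W)$. {\it All second cohomology groups are Tate twisted once.} So $\varphi$ is the crystalline Frobenius divided by $p$, and it fixes $N(X_0)$. The Hodge filtration consists of an isotropic line in degree $1$, the {\it Hodge line}, and of its orthogonal in degree $0$. If $0$ is the only slope of $\varphi$, then $X_0$ is {\it supersingular}. In this case $N(X_0)$ has rank $22$ \cite{MP15}, and $N(X_0)[1/p]$ is a module $\Lambda$ as above \cite{Ogu79}.

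A {\it K3 crystal} in $\Lambda\otimes K_0$ is a self-dual $W$-lattice $H$ such that $p\varphi$ preserves $H$ and has rank $1$ on $H/pH$. Here $\varphi$ acts through $K_0$.

\begin{theorem}[Ogus \cite{Ogu79}, \cite{Ogu83}]\label{thm:ogus}
\begin{itemize}
\item[(1)] Let $X_0$, $X_0'$ be supersingular. An isometry $N(X_0')\simeq N(X_0)$ which takes $H(X_0')$ to $H(X_0)$, and some ample class to an ample class, is induced by a unique isomorphism $X_0\to X_0'$.
\item[(2)] Let $H\subset\Lambda\otimes K_0$ be a K3 crystal and $N=\Lambda\cap H$. Then $(N,H)\simeq(N(X_0),H(X_0))$ for a supersingular $X_0$. The ample cone can be taken to be any given chamber for the roots of $N$.
\end{itemize}
\end{theorem}

\subsection{Liftings}\label{ss:lifting}
Deformations of $X_0$ have no non-trivial automorphisms and are pro-represented by $W[[t_1,\dots,t_{20}]]$. A {\it lift} of $X_0$ is a model together with an identification of its special fiber with $X_0$.

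\begin{theorem}[\cite{Del81}, \cite{LZ19}, {\cite[\S1]{Ogu79}}]\label{thm:deligne}
Let $B\to\bar B$ be a surjection of Artin local $W$-algebras with residue field $k$. Assume that its kernel has nilpotent divided powers, compatible with those of $p$. Let $Z$ be a K3 surface over $\bar B$. Taking the Hodge line is a bijection from the deformations of $Z$ to $B$ onto the isotropic lines of $H^2_\crys(Z/B)$ which lift the Hodge line of $Z$. A line bundle on $Z$ extends to a deformation if and only if its crystalline Chern class is orthogonal to the corresponding line.
\end{theorem}

Let $\sO$ be the ring of integers of the completion $\C_p$ of $\bar K$, and put $\sO_a=\sO/p^a$ for rational $a>0$. This is the union of the Artin rings $\sO_K/p^a$. So Theorem~\ref{thm:deligne} applies to $\sO_b\to\sO_a$ for $a\le b\le\min(2a,1)$, with the trivial divided powers on the square zero kernel. It also applies to $\sO_n\to\sO_1$ for integers $n\ge1$. Every deformation of $X_0$ over $\sO_a$ comes from a lift, and every lift is constant over $\sO_a$ for small $a$.

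\section{Preliminaries on $p$-adic periods}\label{sec:periods}

Here we define period data, recall what we need from integral $p$-adic Hodge theory, and draw two consequences.

\subsection{Period rings}
Let $\Ainf=W(\sO^\flat)$, let $\xi$ generate the kernel of $\theta:\Ainf\to\sO$, and put $d=\varphi(\xi)$. We use $\mu=[\epsilon]-1$, $B_\crys$ and $B_\dR^+$ as in \cite{BMS18}. Note that $\mu$ is prime to $d$. Let $\varpi=p^\flat\in\sO^\flat$ have valuation $1$. Then $d$ modulo $p$ has valuation $p$.

For rational $0<a\le1$ let $A_a$ be the $p$-completed divided power envelope of $\Ainf\to\sO_a$. It is obtained by adjoining the elements $[\varpi^a]^i/i!$. It is local and $p$-torsion free, and $d$ is $p$ times a unit in it. One has $A_1=A_\crys$, and the kernel of $\sO^\flat\to A_1/p$ is $(\varpi^p)$. For $a\le b$ there are maps $A_b\to A_a\to W$ commuting with $\varphi$.

\begin{lemma}\label{lem:nilpotent}
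Let $x\in\ker(A_b\to W)$ and $n\ge1$. Then $x$ maps to $p^nA_a$ for all small $a$, and $\varphi^m(x)\in p^nA_b$ for all large $m$. In particular, a $\varphi$-invariant element of $A_b[1/p]$ is determined by its image in $K_0$.
\end{lemma}
\begin{proof}
Modulo $p^n$, the element $x$ is a finite sum of multiples of elements $[\varpi^c]/i!$ with $c>0$. Fix $r$. For small $a$ such an element is a multiple of $[\varpi^a]^r/i!$ in $A_a$, hence of $r!/i!$. For large $m$ its image under $\varphi^m$ is a multiple of $[\varpi^b]^r/i!$ in $A_b$. Now take $r$ large.
\end{proof}

\subsection{Period data}
An isotropic line $\ell\subset\Lambda\otimes\bar K$ defines a filtration with ${\rm Fil}^1=\ell$, ${\rm Fil}^0=\ell^\perp$ and jumps $-1,0,1$. The subisocrystals of $\Lambda\otimes K_0$ come from the subspaces $\Pi\subset\Lambda\otimes\Q_p$. Such a subspace violates weak admissibility exactly when $\ell\subset\Pi_{\bar K}\subset\ell^\perp$. We therefore call $\ell$ {\it admissible} if it lies in $\Pi_{\bar K}$ for no totally isotropic $\Pi$. In this case, by \cite{CF00},
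$$V(\ell):={\rm Fil}^0(\Lambda\otimes B_\crys)^{\varphi=1}$$
is a quadratic space of dimension $22$ over $\Q_p$, and
\begin{equation}\label{eq:V}
V(\ell)\otimes B_\crys=\Lambda\otimes B_\crys,\qquad V(\ell)\otimes B_\dR^+={\rm Fil}^0(\Lambda\otimes B_\dR).
\end{equation}
An element of $\Lambda\otimes\Q_p$ lies in $V(\ell)$ if and only if it is orthogonal to $\ell$.

\begin{definition}\label{def:period}
A {\it period} on $\Lambda$ is a pair $(\ell,T)$, where $\ell$ is an admissible isotropic line and $T\subset V(\ell)$ is a self-dual $\Z_p$-lattice. A {\it period datum} $(\Lambda,\ell,T,\sK)$ consists of $\Lambda$, a period on it, and a chamber $\sK\subset\Lambda_\R$ for the roots of $\Lambda\cap T$. Isomorphisms are the isometries of the modules $\Lambda$ which respect $\ell$, $T$ and $\sK$.
\end{definition}

Part (1) of the next statement is due to Fargues and Kisin, see \cite[\S4]{BMS18}. Part (2) is contained in \cite[Thms.~1.1, 1.7, 1.8 and \S14]{BMS18}, since the crystalline cohomology of a K3 surface has no torsion.

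\begin{theorem}\label{thm:bms}
\begin{itemize}
\item[(1)] A period $(\ell,T)$ determines a free $\Ainf$-submodule $M$ of $\Lambda\otimes B_\crys$, with $\varphi^*M[1/d]\simeq M[1/d]$, such that
\begin{gather*}
M[1/\mu]=T\otimes\Ainf[1/\mu],\qquad M\otimes A_1[1/p]=\Lambda\otimes A_1[1/p],\\
M\otimes B_\dR^+=\Lambda\otimes B_\dR^+,
\end{gather*}
compatibly with $\varphi$ in the first two equalities. It is the value at $(T,\Lambda\otimes B_\dR^+)$ of a tensor equivalence between pairs $(T,\ B_\dR^+\text{-lattice in }T\otimes B_\dR)$ and free Breuil-Kisin-Fargues modules.
\item[(2)] Let $\fX$ be a model. Its second $p$-adic \'etale cohomology is crystalline, with filtered isocrystal $H(X_0)[1/p]\subset H^2_\dR(X)$. The comparison with $H^2_\dR(X)$ is functorial in the rigid space $X$. If $X_0$ is supersingular, the Hodge line $\ell$ and the \'etale lattice $T$ form a period on $N(X_0)[1/p]$, and
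$$M\otimes A_1=H^2_\crys(\fX_{\sO_1}/A_1),\qquad M\otimes W=H(X_0).$$
\end{itemize}
\end{theorem}

By (1), $M$ is self-dual. Considering morphisms from the unit object gives
\begin{equation}\label{eq:LambdaT}
\Lambda\cap T=\Lambda\cap M .
\end{equation}
We put $M_a=M\otimes A_a\subset\Lambda\otimes A_a[1/p]$ and $M_W=M\otimes W\subset\Lambda\otimes K_0$. The line $\ell$ cuts out a direct summand of $M\otimes_\theta\sO$, and we write $\ell_a\subset M\otimes\sO_a$ for its reduction. In the situation of (2), base change gives $M_a=H^2_\crys(\fX_{\sO_a}/A_a)$, and $\ell_a$ is the Hodge line of $\fX_{\sO_a}$. By Lemma~\ref{lem:nilpotent}, the embedding of this cohomology group in $\Lambda\otimes A_a[1/p]$ is the only one which commutes with $\varphi$ and reduces to the given one over $K_0$. Hence
\begin{equation}\label{eq:rigid}
\text{this embedding depends only on the deformation $\fX_{\sO_a}$ of $X_0$.}
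\end{equation}

Put $w_0=-1$, $w_1=\dots=w_{20}=0$ and $w_{21}=1$.

\begin{lemma}\label{lem:adapted}
The module $M$ of a period has a basis $e_0,\dots,e_{21}$ with the following properties. The vectors $e_0$, $e_{21}$ are isotropic and orthogonal to $e_1,\dots,e_{20}$, one has $(e_0,e_{21})=1$, the vector $\theta(e_{21})$ spans $\ell$, and the vectors $d^{-w_i}\varphi(e_i)$ form a basis of $M$.
\end{lemma}

We call such a basis {\it adapted}. Its existence shows that $M_W$ is a K3 crystal. It also shows that the reduction of $\ell$ in $M_W/pM_W$ is the image of $\{x\in M_W\mid \varphi(x)\in pM_W\}$, so that it depends only on $M_W$.

\begin{proof}
Let $\Psi$ be $d$ times the linearization of $\varphi$, defined on $M'=\varphi^*M$. At the prime $d$ the modules $M$ and $T\otimes\Ainf$ agree. So, after completion at $d$ and transport by $\varphi^{-1}$, the map $\Psi$ becomes
$$\xi:\Lambda\otimes B_\dR^+\to{\rm Fil}^0(\Lambda\otimes B_\dR),$$
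by \eqref{eq:V}. Modulo $\xi$ this map has rank $1$ and kernel $\ell^\perp$. Thus $\Psi(M')\subset M$, and $\Psi$ has rank $1$ over the valuation ring $\Ainf/d$.

Some matrix entry of $\Psi$ is a unit. Otherwise $\varphi$ would preserve the self-dual lattice $M_W$, which would then descend to $\Z_p$, against \eqref{eq:noselfdual}. Hence
$$\Psi\equiv(\,\cdot\,,e)\,v,\qquad \Psi^*\equiv(\,\cdot\,,v)\,e\pmod d$$
for primitive vectors $e\in M'$ and $v\in M$, where $\Psi^*$ is the adjoint and $e$ spans $\varphi^*\ell$ modulo $d$. From $\Psi\Psi^*=d^2$ we get $(e,e)\equiv0$ modulo $d$. By Hensel's lemma we may assume $(e,e)=0$.

Choose $z\in M$ with $(z,v)=1$, and write $\Psi^*z=e+dx$. This vector has square $d^2(z,z)$, so $(x,e)\equiv0$ modulo $d$. Therefore $\Psi x\in dM$, and
$$\Psi e=d^2z-d\Psi x\in d^2M.$$
Write $e=\varphi^*e_{21}$, and complete $e_{21}$ to a basis with the required products. Then $\Psi(\varphi^*e_i)\in dM$ for $1\le i\le20$. So all the vectors $d^{-w_i}\varphi(e_i)$ lie in $M$. Their Gram matrix is invertible, so they form a basis.
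\end{proof}

\begin{lemma}\label{lem:integral}
Let each of $M$, $M'$ be either $\Ainf$ or the module of a period. Let $u:M[1/p]\to M'[1/p]$ be linear and commute with $\varphi$. If $u(M)\subset M'\otimes A_1$, then $u(M)\subset M'$.
\end{lemma}
\begin{proof}
If not, for some $n\ge1$ the matrix $U$ of $p^nu$ is integral and non-zero modulo $p$. Let $\nu$ be the least valuation of its entries in $\sO^\flat$. As $U$ vanishes in $A_1/p$, we have $\nu\ge p$. If $\Phi$, $\Phi'$ are the matrices of $\varphi$, then $d^2U=(d\Phi')\,\varphi(U)\,(d\Phi^{-1})$, and the outer factors are integral by Lemma~\ref{lem:adapted}. So $2p+\nu\ge p\nu$. This is impossible for $\nu\ge p\ge5$.
\end{proof}

\section{Two results on formal models}\label{sec:models}

In this section we classify the lifts of a supersingular K3 surface, and we describe the isomorphisms between generic fibers of models. These are the two halves of Theorem~\ref{IntroThm2}.

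\begin{theorem}\label{thm:lifts}
Let $X_0$ be supersingular and $\Lambda=N(X_0)[1/p]$.
\begin{itemize}
\item[(1)] The map $\fX\mapsto(\ell,T)$ is a bijection from the lifts of $X_0$, up to isomorphism, onto the periods on $\Lambda$ with $M_W=H(X_0)$.
\item[(2)] Restriction to $X_0$ identifies $\Pic(\fX)$ with $\Lambda\cap T$.
\end{itemize}
\end{theorem}

\begin{proof}
In this proof $a\le b\le\min(2a,1)$. The trivial divided powers on the kernel of $\sO_b\to\sO_a$ give a map $A_a\to\sO_b$, through which $A_b\to\sO_b$ factors.

\begin{lemma}\label{lem:step}
Let $M$, $M'$ be the modules of two periods on $\Lambda$. Assume that $M_a=M'_a$, and that $\ell_b=\ell'_b$ in $M_a\otimes_{A_a}\sO_b$. Then $M_b=M'_b$.
\end{lemma}
\begin{proof}
The Frobenius of $\Ainf$ extends to a map $\psi:A_a\to A_b$, and the Frobenius of $A_b$ is the composite of $A_b\to A_a$ with $\psi$. The kernel $J$ of $A_a\to\sO_b$ is generated by $p$, $[\varpi^b]$ and the elements $[\varpi^a]^i/i!$ with $i\ge2$. We claim that $\psi(J)\subset pA_b$. This is clear for the first two generators. Moreover $\psi([\varpi^a]^i/i!)$ is a multiple of $[\varpi^b]^r/i!$, hence of $r!/i!$, where $r=\lfloor pi/2\rfloor$. The interval $(i,r]$ contains a multiple of $p$, and the claim follows.

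Take adapted bases and write $e_j=\sum_i y_{ij}e_i'$ with $y_{ij}\in A_b[1/p]$. By assumption the image $z_{ij}$ of $y_{ij}$ in $A_a[1/p]$ lies in $A_a$. The two lines agree modulo $J$, and so do their orthogonals. Thus $z_{ij}\in J$ whenever $w_i<w_j$, and $z_{21,21}$ is a unit. The equation $(e_{21},e_{21})=0$ then gives $z_{0,21}\in J^2$. Applying $\varphi$ we find
$$d^{-w_j}\varphi(e_j)=\sum_i d^{\,w_i-w_j}\psi(z_{ij})\cdot d^{-w_i}\varphi(e_i').$$
By the claim, all the coefficients lie in $A_b$. So $M_b\subset M_b'$, and equality follows by symmetry.
\end{proof}

{\it Injectivity.} Let $\fX$, $\fX'$ have the same period, with module $M$. They agree over $\sO_a$ for small $a$. Suppose that they agree over some $\sO_a$. By \eqref{eq:rigid}, they give the same identification of $H^2_\crys(\fX_{\sO_a}/\sO_b)$ with $M\otimes\sO_b$, and both Hodge lines are $\ell_b$. By Theorem~\ref{thm:deligne} they agree over $\sO_b$. After finitely many steps we reach $\sO_1$. The same argument, with $\theta:A_1\to\sO_n$, shows that they agree over every $\sO_n$. So they define the same point of the deformation space.

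\medskip

{\it Surjectivity.} Let $(\ell,T)$ be a period with $M_W=H(X_0)$. Say that a lift $\fX'$, with period $(\ell',T')$, is {\it $a$-close} if $M'_a=M_a$ and $\ell'_a=\ell_a$.

Any lift is $a$-close for small $a$. Indeed, take bases of $M$ and $M'$ with the same image in $H(X_0)$. The two transition matrices have entries in $A_1[1/p]$ and reduce to the identity over $K_0$. By Lemma~\ref{lem:nilpotent} they are integral over $A_a$ for small $a$. The two lines agree over $k$ by the remark after Lemma~\ref{lem:adapted}, hence over $\sO_a$ after a further decrease of $a$.

Let $\fX'$ be $a$-close. The line $\ell_b\subset M_a\otimes\sO_b=H^2_\crys(\fX'_{\sO_a}/\sO_b)$ defines a deformation of $\fX'_{\sO_a}$ to $\sO_b$. Extend it to a lift $\fX''$. By \eqref{eq:rigid} we have $M''_a=M_a$, and $\ell''_b=\ell_b$ by construction. By Lemma~\ref{lem:step}, $\fX''$ is $b$-close.

So there is a $1$-close lift $\fX'$. Choose $K$ over which $\fX'$ and $\ell$ are defined. Then $\ell$ cuts out an isotropic line in $H^2_\crys(\fX'_{\sO_K/p}/\sO_K)$ which lifts the Hodge line modulo $p$. Theorem~\ref{thm:deligne} gives a lift $\fX''$ over $\sO_K$, congruent to $\fX'$ modulo $p$, with Hodge line $\ell$. Now $T''$ and $T$ are lattices in the same space $V(\ell)$, so $M''[1/p]=M[1/p]$. Since $M''_1=M_1$, Lemma~\ref{lem:integral} gives $M''=M$, that is, $T''=T$. This proves (1).

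\medskip

{\it Line bundles.} Restriction is injective because $H^1(X_0,\sO_{X_0})=0$. Let $x\in N(X_0)$. If $x$ extends over $\sO_a$, its crystalline Chern class in $M_a$ is $\varphi$-invariant, so it equals $x$ by Lemma~\ref{lem:nilpotent}.

Suppose that $x$ extends to $\fX$. Then $x\in M_1$ and $x\perp\ell$. So $p^nx\in T$ for some $n$, and $x\in M[1/p]$ by \eqref{eq:LambdaT}. Lemma~\ref{lem:integral} gives $x\in M$, hence $x\in T$.

Conversely, let $x\in\Lambda\cap T$. Then $x\in M$, so $x\in\Lambda\cap H(X_0)=N(X_0)$. Its image in $M\otimes\sO$ is orthogonal to $\ell$. It extends over $\sO_a$ for small $a$, and by Theorem~\ref{thm:deligne} it extends step by step over every $\sO_n$. As the locus over which $x$ extends is closed in the deformation space, $x$ extends to $\fX$. This completes the proof of Theorem~\ref{thm:lifts}.
\end{proof}

Since $\fX$ is regular with integral special fiber, we also have $\Pic(X)=\Pic(\fX)$. For a smooth rational curve $E\subset X_0$ one has $H^1(X_0,\sO(E))=0$. So Theorem~\ref{thm:lifts}(2) gives
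\begin{equation}\label{eq:curve}
E\text{ lifts to }\fX\iff [E]\in T .
\end{equation}

Now let $\fX$, $\fX'$ be models with arbitrary special fibers, and let $f:X\to X'$ be an isomorphism. By Theorem~\ref{thm:bms}(2) it induces an isomorphism
$$f^*:H(X_0')[1/p]\to H(X_0)[1/p].$$
Let $\Gamma\subset\fX\times\fX'$ be the flat closure of its graph. The special fiber $\Gamma_0$ is an effective $2$-cycle, and as a correspondence it induces
$$f^\sharp:N(X_0')\to N(X_0).$$

\begin{theorem}\label{thm:flops}
The isomorphism $f$ is a composite of flops, in the sense of Lemma~\ref{lem:flop} below, and of an isomorphism of models. If $f^\sharp$ takes some ample class to an ample class, then $f$ extends to an isomorphism $\fX\to\fX'$. If $X_0$ is supersingular, then $f^*$ is the linear extension of $f^\sharp$.
\end{theorem}

\begin{proof}
We begin with the cycle $\Gamma_0$.

\begin{lemma}\label{lem:cycle}
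\begin{itemize}
\item[(1)] The map $f^\sharp$ is an isometry, is functorial in $f$, and takes the specialization of a curve on $X'$ to the specialization of its inverse image.
\item[(2)] One has $\Gamma_0={\rm graph}(f_0)+\sum_i m_i\,C_i\times C_i'$, where $f_0:X_0\to X_0'$ is an isomorphism, the $C_i$, $C_i'$ are curves, and $m_i>0$. If the sum is empty, $f$ extends to an isomorphism of models.
\end{itemize}
\end{lemma}
\begin{proof}
Coherent sheaves on the generic fiber of a product of models are coherent sheaves on the formal scheme, modulo $p$-power torsion sheaves. Derived restriction to the special fiber kills the classes of the latter. So it defines a specialization map on Grothendieck groups. This map commutes with derived tensor products, and with pull-back and push-forward along the projections. Hence the classes $[\sO_{\Gamma_0}]$ compose as the isomorphisms $f$ do, and their action commutes with specialization. This action preserves the filtration by codimension, and is given by $f^\sharp$ on the graded piece $N$. Transposing the graph shows that $(f^{-1})^\sharp$ is the adjoint of $f^\sharp$, as well as its inverse. This proves (1).

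The projection $\Gamma\to\fX$ is an isomorphism on generic fibers. As $\fX$ is normal, it is an isomorphism over any open subset of $X_0$ over which it is finite. Such an open subset $U\ne\emptyset$ exists, since $\Gamma_0$ has dimension $2$. So exactly one component of $\Gamma_0$ dominates $X_0$, birationally and with multiplicity $1$, and $f$ extends to $\fX|_U\to\fX'$. Let $\omega$, $\omega'$ generate the relative canonical sheaves. Then $f^*\omega'=c\,\omega$ with $c\in\sO_K$, and $c$ is a unit by symmetry. Thus $U\to X_0'$ is \'etale, and our component is also the one which dominates $X_0'$. It is the graph of a birational map of K3 surfaces, that is, of an isomorphism. Any other component is a product of two curves. If there is none, both projections of $\Gamma$ are finite, hence isomorphisms.
\end{proof}

\begin{lemma}\label{lem:flop}
Let $E\subset X_0$ be a smooth rational curve which does not lift to $\fX$. There are a lift $\fX^+$ of $X_0$ and an isomorphism $\iota:X\to X^+$, called the flop of $E$, such that $\iota^\sharp=s_E$ and $\iota^*\in\{1,s_E\}$. If $X_0$ is supersingular, then $\iota^*=s_E$.
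\end{lemma}
\begin{proof}
Contract $E$ to a node $y\in Y_0$. This singularity is rational, so $\fX$ blows down to a flat formal deformation $\fY$ of $Y_0$. The completion of $\fY$ at $y$ has an equation $uv=z^2-c$ with $c\in\sO_K$. The simultaneous resolutions of $\fY$ correspond to the square roots $s$ of $c$, and are obtained locally by base change from a small resolution of the cone $uv=z^2-s^2$ (\cite{Ar74}, compare \cite[\S4]{LM18}). Let $s$ correspond to $\fX$ and let $\fX^+$ correspond to $-s$. As $E$ does not lift, $s\ne0$.

Locally, $\fX$ and $\fX^+$ record the row space and the column space of the singular matrix
$$\begin{pmatrix}z+s&u\\ v&z-s\end{pmatrix}.$$
Its entries generate the open ideal $I=(u,v,z,s)$, supported at $y$. Both spaces are defined wherever $I$ is invertible. So the blow-ups of $\fX$, $\fY$ and $\fX^+$ along $I$ coincide. They are admissible blow-ups, and this gives $\iota$. Their special fiber contains a quadric which maps onto $E\times E$. Hence $\iota$ does not extend to the models, and its cycle is the diagonal plus $m\,E\times E$ with $m>0$. As $\iota^\sharp$ is an isometry, $m=1$ and $\iota^\sharp=s_E$.

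Both $\fX$ and $\fX^+$ map properly to $\fY$, and isomorphically over $U=X_0\setminus E$. So they define the same restriction map from $H^2_\dR(X)$ to the rigid cohomology $H^2_{\rm rig}(U/K)$. By purity \cite{Be97}, the kernel of $H(X_0)\otimes K\to H^2_{\rm rig}(U/K)$ is spanned by $[E]$. Thus $\iota^*x-x$ is a multiple of $[E]$ for all $x$. As $\iota^*$ respects cup products, it is a similitude. It therefore preserves $[E]^\perp$, is the identity there, and is an isometry. So $\iota^*\in\{1,s_E\}$.

Finally, let $X_0$ be supersingular and suppose that $\iota^*=1$. Then $\fX$ and $\fX^+$ have the same period, so they are isomorphic lifts by Theorem~\ref{thm:lifts}. The isomorphism induces an automorphism of $\fY$ which is trivial on $Y_0$. Since $p$ is odd, vector fields on $Y_0$ vanish at the node and lift to $X_0$, so there are none. The automorphism is thus trivial. This means that $\iota$ extends to the models, a contradiction.
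\end{proof}

Let $h'$ be an ample class on $X_0'$, and put $h=f^\sharp h'$ and $h_0=f_0^*h'$. By Lemma~\ref{lem:cycle},
$$h=h_0+Z,\qquad Z=\sum_i m_i\,(h',C_i')\,C_i,\qquad (h+h_0,Z)=(h,h)-(h_0,h_0)=0 .$$
If $h$ is ample, the sum is therefore empty and $f$ extends.

In general $(h,h)>0$ and $(h,h_0)>0$, and $h$ is orthogonal to no root. So if $h$ is not ample, there is a smooth rational curve $E$ with $(h,E)<0$. It does not lift to $\fX$, since otherwise $(f^{-1})^\sharp E$ would be effective by Lemma~\ref{lem:cycle}(1). Replace $f$ by $f\circ\iota^{-1}$, where $\iota$ is the flop of $E$. This replaces $h$ by $s_E(h)$, which has smaller positive degree with respect to a fixed ample class of $X_0$. After finitely many flops, $h$ is ample.

The last assertion holds for isomorphisms of models and for flops, hence in general. This completes the proof of Theorem~\ref{thm:flops}.
\end{proof}

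\section{Proof of Theorems \ref{IntroThm2} and \ref{IntroThm1}}\label{sec:main}

By Theorem~\ref{thm:flops}, the special fiber of a model is determined by $X$ up to isomorphism. If it is supersingular, the {\it period datum} of the model is $(N(X_0)[1/p],\ell,T,\sK)$, where $\sK$ is the chamber for the roots of $\Lambda\cap T\subset N(X_0)$ which contains the ample cone of $X_0$.

\begin{proof}[Proof of Theorem~\ref{IntroThm2}]
Choose a model for each surface. We first check that $f^\sharp$ is an isomorphism of period data. It respects $\ell$ and $T$, since it agrees with $f^*$. For $\sK$ it is enough to consider the flop of a curve $E$. The only roots of $N(X_0)$ which separate the ample cone from its image under $s_E$ are $\pm[E]$. By \eqref{eq:curve} they are not in $T$. So the two cones lie in the same chamber $\sK$.

The functor is faithful. Indeed, an automorphism with $f^\sharp=1$ extends to the model by Theorem~\ref{thm:flops}. It is trivial on $X_0$ by Theorem~\ref{thm:ogus}(1), hence trivial.

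It is full. Let $u$ be an isomorphism from the datum of $\fX'$ to that of $\fX$. It takes $M'$ to $M$, hence $H(X_0')$ to $H(X_0)$ and $N(X_0')$ to $N(X_0)$. Let $h\in\sK$ be the image of an ample class. If $h$ is not ample, there is a smooth rational curve $E$ with $(h,E)<0$. As $h$ and the ample cone both lie in $\sK$, we have $[E]\notin T$, and $E$ can be flopped by \eqref{eq:curve}. As in the proof of Theorem~\ref{thm:flops}, finitely many flops make $h$ ample. Then $u$ is induced by an isomorphism $X_0\to X_0'$, by Theorem~\ref{thm:ogus}(1). Through it, $\fX$ and $\fX'$ are lifts of $X_0$ with the same period. By Theorem~\ref{thm:lifts} the isomorphism lifts.

It is essentially surjective. Given $(\Lambda,\ell,T,\sK)$, the lattice $M_W$ is a K3 crystal by Lemma~\ref{lem:adapted}. By \eqref{eq:LambdaT}, $N=\Lambda\cap M_W$ contains $\Lambda\cap T$. So $\sK$ contains a chamber for the roots of $N$. Theorem~\ref{thm:ogus}(2) gives a surface $X_0$ with this ample cone, and Theorem~\ref{thm:lifts} gives a lift with period $(\ell,T)$.
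\end{proof}

We turn to Theorem~\ref{IntroThm1}, and keep its notation.

\begin{lemma}\label{lem:supersingular}
If an automorphism $f$ of a $p$-adic K3 surface has a determinant which is not a root of unity, then $X_0$ is supersingular.
\end{lemma}
\begin{proof}
Let $N^\perp$ be the orthogonal complement of $N(X_0)$ in $H(X_0)[1/p]$. By Theorem~\ref{thm:flops} and Lemma~\ref{lem:flop}, $f^*$ is an isometry which acts on $N^\perp$ as an automorphism $f_0$ of $X_0$ does. By \cite{ES13}, $f_0$ acts with finite order on the orthogonal complement of $N(X_0)$ in \'etale cohomology with coefficients prime to $p$. By \cite{KM74}, its characteristic polynomials on \'etale and crystalline cohomology agree. So the eigenvalues of $f^*$ on $N^\perp$ are roots of unity, and the Hodge line is orthogonal to $N^\perp$. The part of negative slope lies in $N^\perp$, hence in ${\rm Fil}^0$. By weak admissibility it is zero. By duality, $0$ is the only slope.
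\end{proof}

Let $x\mapsto\bar x$ be the involution of $F$ over $F^+$. Let $\tau:F\to\bar K$ send $\alpha$ to $\delta_p$, and let $\fP$ be the prime of $F$ which it induces. When $\fp$ does not split, we filter $F_\fP\otimes_{\Q_p}\bar K$ by placing the $\tau$-eigenline in degree $1$, the $\bar\tau$-eigenline in degree $-1$, and the others in degree $0$. This is the filtration defined by an admissible isotropic line for the form ${\rm tr}(x\bar x')$. So by \cite{CF00},
\begin{equation}\label{eq:y}
{\rm Fil}^0(F_\fP\otimes B_\crys)^{\varphi=1}=y\,F_\fP
\end{equation}
for a unit $y$ of $F_\fP\otimes B_\crys^{\varphi=1}$. The next lemma is a special case of \cite[Prop.~1.20]{RZ96}. We include a short proof.

\begin{lemma}\label{lem:norm}
The element $y\bar y$ lies in $F^+_\fp$ and is not a norm from $F_\fP$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the Fargues-Fontaine curve of $\C_p^\flat$ over $F_\fP$ \cite{FF18}. Its closed points have degree $1$, principal divisors have degree $0$, and the global functions are $F_\fP$. The involution acts on $\mathcal C$ and fixes no closed point. The element $y$ is a rational function on $\mathcal C$. By the choice of the filtration its divisor is $\bar x-x$, where $x$ is the point given by $\tau$. So $y\bar y$ is a constant, fixed by the involution.

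If it is a norm, we may rescale $y$ so that $y\bar y=1$. By Hilbert's Theorem 90, $y=\bar z/z$ for a rational function $z$. Then ${\rm div}(z)-x$ is invariant, so it has even degree. But its degree is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroThm1}]
The field $F^+$ is totally real. One real place $v_0$ splits in $F$, namely the one given by the real roots of $S$. The other real places do not split. Let $v_1$ be the one given by $\delta$.

\medskip

{\it The complex side.} By Section~\ref{ss:torelli}, a pair in (a) amounts to a triple $(L,\C\omega,\sK)$ with an automorphism $g$ such that $g\omega=\delta\omega$. As $g$ has at most one eigenvalue of absolute value $>1$, the polynomial $S$ divides its characteristic polynomial exactly once. So there is an orthogonal decomposition
$$L_\Q=U\oplus P,\qquad U=\ker S(g),\qquad P=L_\Q\cap\omega^\perp .$$
Here $U$ is an $F$-vector space of dimension $1$, and $(xu,u')=(u,\bar xu')$ for $x\in F$. The space $U_\R$ is the orthogonal sum of planes $U_v$, indexed by the real places of $F^+$. The plane $U_{v_0}$ has signature $(1,1)$ and $U_{v_1}$ is positive definite. Hence $P$ and the remaining planes are negative definite. The line $\C\omega$ is the $\delta$-eigenline. To give $\sK$ is to give a component of $\{(x,x)>0\}$ in $U_{v_0}$, and a $g$-invariant Weyl chamber in $P_\R$ for the finite root system of $L\cap P$.

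\medskip

{\it The $p$-adic side.} By Lemma~\ref{lem:supersingular} and Theorem~\ref{IntroThm2}, a pair in (b) amounts to a period datum with an automorphism $f$ which acts on $\ell$ by $\delta_p$. As before, $\Lambda_\Q=U'\oplus P$, where $U'=\ker S(f)$ has dimension $1$ over $F$ and $P=\Lambda_\Q\cap\ell^\perp$. Now $P$ and all the planes $U'_v$ with $v\ne v_0$ are negative definite. The line $\ell$ is the $\delta_p$-eigenline. To give $\sK$ is to give a component of $\{(x,x)>0\}$ in $U'_{v_0}$, and an $f$-invariant Weyl chamber in $P_\R$ for the roots of $\Lambda\cap T\subset P$.

The smallest subspace of $\Lambda\otimes\Q_p$ containing $\ell$ after extension of scalars is $U'\otimes_FF_\fP$. It is totally isotropic if and only if $\fP\neq\bar\fP$. So the $\delta_p$-eigenline is admissible if and only if $\fp$ does not split. This proves (1).

\medskip

{\it The correspondence.} Assume that $\fp$ does not split. By class field theory there is $c\in F^+$, $c\ne0$, which fails to be a local norm from $F$ exactly at $v_1$ and $\fp$. Multiplying by a norm, we may assume $c>0$ at $v_0$. For each finite place $v\ne\fp$ of $F^+$ choose $y_v\in F\otimes_{F^+}F^+_v$ with $y_v\bar y_v=c^{-1}$, a unit for almost all $v$. The norms have index $2$ in $(F^+_\fp)^\times$. So by Lemma~\ref{lem:norm} we can choose the generator $y_\fp=y$ in \eqref{eq:y} with $y_\fp\bar y_\fp=c^{-1}$. These choices depend only on $S$, $\delta$ and $\delta_p$.

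Start with $(L,\C\omega,\sK,g)$. Let $U'$ be $U$ with the form $(cu,u')$. Put $Q=U'\oplus P$, let $f=g$ act on it, and let $\ell$ be the $\delta_p$-eigenline. Only the plane at $v_1$ changes sign, so $Q$ has signature $(1,21)$. The determinant is multiplied by the square $N_{F/\Q}(c)$. The line $\ell$ is admissible, and the filtration is trivial on the orthogonal complement of $U'_\fp$ in $Q\otimes\Q_p$. Hence
$$V(\ell)=y_\fp U'_\fp\oplus(U'_\fp)^\perp .$$
Multiplication by $y_v$ on each $U_v$, together with the identity on $P$, defines equivariant isometries
$$j_q:L\otimes\Q_q\to Q\otimes\Q_q\quad(q\ne p\text{ prime}),\qquad j_p:L\otimes\Q_p\to V(\ell).$$
For almost all $q$ we have $j_q(L\otimes\Z_q)=L\otimes\Z_q$. So there is a unique $\Z[1/p]$-lattice $\Lambda\subset Q$ with $\Lambda\otimes\Z_q=j_q(L\otimes\Z_q)$ for all $q\ne p$. It is as in Section~\ref{ss:lattices}. Put $T=j_p(L\otimes\Z_p)$, which is self-dual. All the maps $j$ are the identity on $P$, so
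\begin{equation}\label{eq:pic}
\Lambda\cap T=L\cap P .
\end{equation}
The two descriptions of $\sK$ therefore match, and we have obtained a period datum with an automorphism $f$.

An isomorphism between two complex data which commutes with the automorphisms is $F$-linear on $U$. So it commutes with the maps $j$, and the same linear map is an isomorphism of the period data. Thus we have a functor. Its inverse is obtained by scaling the form of $U'$ by $c^{-1}$ and pulling the local lattices back along the maps $j$. This gives an even unimodular lattice of signature $(3,19)$, in which the plane at $v_1$ is positive definite. The two groupoids are therefore equivalent.

\medskip

By construction the characteristic polynomials agree. By \eqref{eq:pic} and Theorem~\ref{thm:lifts}(2) the Picard lattices agree. They are negative definite, so $X$ is not algebraic. Finally, $U$ is the smallest rational subspace which contains the period line after extension of scalars, on either side. So any isometry preserving this line preserves $U$. Its commutator with $\alpha$ fixes the line pointwise, hence is trivial on $U$. Thus every automorphism of either datum is $F$-linear on $U$ and commutes with the maps $j$. This gives $\Aut(Y)\simeq\Aut(X)$.
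\end{proof}

\begin{proof}[Proof of Corollary~\ref{IntroCor}]
A Salem polynomial $S$ of degree $22$ is the characteristic polynomial of an isometry of the even unimodular lattice of signature $(3,19)$ if and only if $|S(1)|$, $|S(-1)|$ and $-S(1)S(-1)$ are squares (\cite{GMc02}, \cite[Thm.~A]{BT20}). The third condition follows from the other two, as $S(1)<0<S(-1)$. For such an isometry exactly one of the planes $U_v$ is positive definite, and $P=0$. So it comes from a pair as in Theorem~\ref{IntroThm1}(2)(a), for a suitable $\delta$. On the other hand, an automorphism of a $p$-adic K3 surface with characteristic polynomial $S$ has a root of $S$ as its determinant. The corollary now follows from Theorem~\ref{IntroThm1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{IntroProp}]
Let $N=N(X(p))$ and $H=H(X(p))$. Let $G$ be the intersection of ${\rm SO}(N)$ with the image of $\Aut(X(p))$. We first show, along the lines of \cite{EOY14}, that $G$ is Zariski dense in ${\rm SO}(N)$.

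The surface $X(p)$ has an elliptic fibration of positive Mordell-Weil rank \cite[\S5]{EOY14}. If $e$ is the fiber class, a suitable translation $u$ satisfies $(u-1)^2x=m\,(x,e)\,e$ with $m\ne0$. So a subspace of $N_\R$ invariant under $\Aut(X(p))$ contains $e$ or is orthogonal to $e$. The orbit of $e$ spans $N_\R$, since some automorphism has an irreducible characteristic polynomial \cite[Thm.~1.1]{Br16}. Hence the action on $N_\R$ is irreducible, and this implies density by \cite[Prop.~1]{BH04}. It follows that the closure $\bar G$ of $G$ in ${\rm SO}(N\otimes\Z_p)$ is open, because its Lie algebra is a non-zero ideal of a simple Lie algebra.

As the Artin invariant is $1$, there is an orthogonal decomposition $N\otimes\Z_p=\Pi\oplus N_1$, with $N_1$ unimodular of rank $20$. Then $H=H_\Pi\oplus(N_1\otimes W)$, where $H_\Pi$ is a unimodular lattice in $\Pi\otimes K_0$. The Hodge line of $X(p)$ is isotropic and orthogonal to $N_1$. So it is the reduction of one of the two isotropic lines of $H_\Pi$, say $\ell_0$. The open group $\bar G$ contains a rotation $\gamma_0$ of $\Pi$ of infinite order, extended by the identity on $N_1$. It acts on $\ell_0$ by a simple eigenvalue different from $\pm1$. By Hensel's lemma, every $\gamma$ close to $\gamma_0$ has an isotropic eigenline in $H$ which lifts the Hodge line.

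The isometries with an eigenvalue which is a root of unity of degree at most $22$ over $\Q$ form a proper Zariski closed subset of ${\rm SO}(N)$, since the rank is even. It is nowhere dense in $\bar G$. So we can choose $\gamma=f_0^*\in G$ close to $\gamma_0$ and outside this subset. By Section~\ref{ss:lattices} its characteristic polynomial is a Salem polynomial of degree $22$. By Theorem~\ref{thm:deligne} its eigenline defines a model over $W$. As this line is invariant under $f_0^*$, the automorphism $f_0$ lifts to the model.
\end{proof}

\end{document}
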